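# Zero-cycles and rational points on rationally connected varieties and their pencils over a global function field

Claude

*Autonomous unpublished manuscript*

*Résumé.* Soit $X$ une variété projective et lisse sur un corps global de caractéristique $p$, dont le corps des fonctions est aussi celui d'une variété séparablement rationnellement connexe $Y$ sur un corps global. En l'absence d'obstruction de Brauer–Manin, $X$ possède un zéro-cycle de degré une puissance de $p$, et même de degré 1 si $Y$ est géométriquement rationnelle.

*Summary.* Let $X$ be a smooth projective variety over a global field of characteristic $p$. Suppose that its function field is also that of a separably rationally connected variety $Y$ over some global field. If there is no Brauer–Manin obstruction, we show that $X$ has a zero-cycle whose degree is a power of $p$. No regular model is assumed. We obtain degree 1 under a condition on $Y$ which all geometrically rational varieties satisfy. This covers the hypersurfaces $f+tg=0$ in every dimension, degree and characteristic. On smooth cubic hypersurfaces of dimension at least 2 we obtain a rational point.

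## §1. Introduction

Let $\mathbf F$ be a finite field of characteristic $p$, with $q$ elements. The *index* of a variety is the gcd of the degrees of its closed points. The following conjecture goes back to Colliot-Thélène and Sansuc [CT/S81] and to Kato and Saito [K/S86].

**Conjecture.** *A smooth, projective, geometrically integral variety $X$ over a global field has index 1 as soon as some family of local zero-cycles of degree 1 is orthogonal to $\mathrm{Br}(X)$.*

Over a function field, Saito [S89] reduced the prime-to-$p$ part to the integral Tate conjecture for 1-cycles on a smooth projective model of $X$ over $\mathbf F$. Colliot-Thélène and Swinnerton-Dyer [CT/SD12] applied this to surfaces whose model is a rational threefold. They deduced the conjecture for the surfaces $f+tg=0$ of degree prime to $p$, and its analogue for rational points in degree 3. Parimala and Suresh [P/S16] treated certain conic bundles, and Tian [T25] geometrically rational surfaces.

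The strongest result known to us is that of Tian and Xu [T/X26], for separably rationally connected varieties. It excludes the prime $p$. It also assumes a smooth projective model, whose existence is open when $\dim X\ge3$.

In this paper, an *SRC variety* is a smooth, projective, geometrically separably rationally connected variety of positive dimension. For such a variety $Y$, let $\Lambda$ be the group of 1-cycles on $\overline Y$ modulo algebraic equivalence. Consider the condition

**(P)** *The intersection pairing $\mathrm{Pic}(\overline Y)\times\Lambda\to\mathbf Z$ is perfect after localization at $p$.*

It holds if $\overline Y$ is rational, or has a unirational parametrization of degree prime to $p$.

Our main result is Theorem 19. *Suppose that the function field of $X$ is isomorphic, as an abstract field, to that of an SRC variety $Y$ over a global function field. Then the prime-to-$p$ part of the conjecture holds for $X$. If $Y$ satisfies (P), the whole conjecture holds for $X$.* One may take $X=Y$. One may also take for $X$ any variety with rational total space, in any dimension, and such an $X$ is often of general type. We do not settle the $p$-part when (P) fails.

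Section 2 treats $f+tg=0$ directly, with the explicit Brauer class asked for in [CT/SD12]. Sections 3 to 5 are geometric. Section 6 produces rational points on $Y$ over constant field extensions. Section 7 proves the main result, together with approximation in the Chow groups of $Y$. Section 8 deals with cubic hypersurfaces.

As in Kollár–Szabó [Ko/Sz03] and Tian [T17], we look for a Frobenius-stable component of a space of curves and apply the Lang–Weil estimates. The work lies in showing that the Brauer group is the only obstruction to finding such a component. Away from $p$ this uses theorems of Tian and Xu, applied only to $\overline Y$.

*Notation.* Given a prime $\ell$, we let $\chi$ be the character of $\mathrm{Gal}(\overline{\mathbf F}/\mathbf F)$ which sends Frobenius to $1/\ell$. For a local field $L\supset\mathbf F$ with residue field $\mathbf F_L$,
$$\mathrm{inv}_L(\chi,a)=[\mathbf F_L:\mathbf F]\,\mathrm{ord}_L(a)/\ell .$$
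Cohomology with coefficients in $\mu_N$ is flat cohomology.

## §2. Pencils of hypersurfaces of arbitrary degree

**Theorem 1.** *Let $f,g$ be nonproportional forms of degree $d$ over $\mathbf F$ in $x_0,\dots,x_n$, with $n\ge2$. Let $k=\mathbf F(t)$. Suppose that the $k$-variety $X$ given by $f+tg=0$ is smooth, and let $\Gamma$ be the $\mathbf F$-scheme $f=g=0$.*

*(i) If a prime $\ell$ divides the index of $\Gamma$, then $\alpha=(\chi,f/x_0^d)$ lies in $\mathrm{Br}(X)$, and $\sum_v\mathrm{inv}_v\,\alpha(z_v)=1/\ell$ for every family of local zero-cycles $z_v$ of degree 1.*

*(ii) The conjecture holds for $X$. If $n\geq4$, the Hasse principle holds for zero-cycles of degree 1 on $X$.*

*Proof.* As $X$ is smooth, $f$ and $g$ are coprime. Thus $\Gamma$ has degree $d^2$, and $\ell$ divides $d$. By Lang–Weil, each irreducible component of $\Gamma$ splits into $\ell$ conjugates over $\mathbf F_{q^\ell}$. The divisor of $f/x_0^d$ on $X$ is $\Gamma_k$ minus $d$ times a hyperplane section, so it is a norm from $\mathbf F_{q^\ell}(t)$. Hence $\alpha\in\mathrm{Br}(X)$.

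Let $L/k_v$ be finite, and let $x\in X(L)$ have coprime integral coordinates. By continuity we may assume $x_0f(x)\ne0$. If $\ell$ does not divide $[\mathbf F_L:\mathbf F]$, the reduction of $x$ is not on $\Gamma$. Then $f(x)=-tg(x)$ gives $\mathrm{ord}_Lf(x)=\max(\mathrm{ord}_Lt,0)$. In all cases, therefore,
$$\mathrm{inv}_L\,\alpha(x)=[\mathbf F_L:\mathbf F]\max(\mathrm{ord}_Lt,0)/\ell\in\mathbf Q/\mathbf Z.$$
This is $[L:k_v]/\ell$ at the place $t=0$, and $0$ elsewhere. This proves (i).

Since $\Gamma_k\subset X$, the index of $X$ divides that of $\Gamma$, and the conjecture follows. If $n\ge4$, then $\mathrm{Pic}(\overline X)=\mathbf Z$, so $\alpha$ is constant. The formula in (i) then shows that no family $(z_v)$ exists. QED

## §3. Combs

In §§3–5 the ground field $\kappa$ is algebraically closed. We use the standard properties of free and very free rational curves [Ko96]. We also use the following fact.

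(∗) A smooth connected scheme or stack over a field is geometrically irreducible if it receives a morphism from a geometrically irreducible variety.

**Lemma 2.** *Let $V$ be an SRC variety. There is a component $W$ of the scheme of very free maps $\varphi:\mathbf P^1\to V$ such that $\varphi\mapsto\varphi(0)$ is surjective, and the smooth map $\varphi\mapsto(\varphi(0),\varphi(1))$ has geometrically irreducible generic fibre.*

We call $W$ a *connecting family*.

*Proof.* By [T/X26, Prop. 3.2], for each point $x$ the very free maps with $\varphi(0)=x$ have a component $W_x$ on which evaluation at a second point is surjective, with geometrically irreducible generic fibre. Take for $x$ the geometric generic point of $V$, and let $W$ be the component containing $W_x$. Evaluation at 1 on $W$ is surjective, and by (∗) its generic fibre is geometrically irreducible. By reparametrization, the same holds at 0. So $W_x$ is the whole fibre of $W$ over $x$. QED

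Let $C$ be a projective nodal curve. A *fibration* is a smooth separated morphism $\mathcal Z\to C$ of finite type which is projective with SRC fibres outside a given finite set of smooth points of $C$. These points are called *bad*, and the other fibres *good*. In a family of fibrations, the bad locus is finite over the base. We write $\mathcal T$ for the relative tangent bundle.

A *tree* is a map from a connected nodal curve of arithmetic genus 0 to a good fibre. A *comb* is a $C$-morphism $f:\tilde C\to\mathcal Z$, where $\tilde C$ is $C$ with trees attached at smooth points. Its restriction to $C$ is a section, the *handle*. We write $f+E$ for the result of attaching a further tree $E$ at a smooth point of $\tilde C$. Trees and combs are parametrized by algebraic stacks locally of finite type.

A *weight* with values in an abelian group $G$ is a locally constant function $\psi$ on trees which is the sum of its values on the components. Let $\Pi(C)$ be the $G$-set of symbols $[f]+g$, with $f$ a comb and $g\in G$, subject to two relations:

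- $[f]$ is constant in connected families;
- $[f+E]=[f]+\psi(E)$.

This set is unchanged by algebraically closed extension of $\kappa$. When $G=0$, sections with the same class are called *equivalent*.

Let $D$ be a finite set of smooth points of $C$ carrying no tree. The curves $\tilde C\to C$ form a smooth stack, and their first order deformations map to $H^1(\tilde C,f^*\mathcal T(-D))$. If this map is onto, we call $f$ *unobstructed* relative to $D$. The stack of combs is then smooth at $f$, and so is evaluation at $D$. In a family of fibrations, the stack is then smooth over the base at $f$.

The next lemma is the usual smoothing of combs ([Ko96], [GHS03]).

**Lemma 3.** *One can attach a set $\mathbf E$ of very free curves at general points of $\tilde C$ so that $f+\mathbf E$ is unobstructed relative to $D$, and deforms, with fixed values on $D$, to a section $s$ with $H^1(s^*\mathcal T(-D))=0$. The curves may be taken from any open family of very free curves covering all the good fibres.*

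*Proof.* Attaching a free curve does not change $H^1$. Attach $\varphi$ at $c$, with $\varphi(0)=f(c)$, and let $x$ be a parameter at $c$. Smooth the new node by blowing up $c$ in the trivial deformation of $\tilde C$. The class of this deformation in $H^1$ is the coboundary of the polar part $\varphi'(0)/x$. Since $\varphi$ is very free, $\varphi'(0)$ can be taken general. By Serre duality these classes span $H^1$.

Attach two disjoint sets of curves, each giving a spanning set. The new comb is unobstructed. Any node other than those of $C$ can be smoothed to first order, by compensating with a set which does not involve it. So the general deformation is an unobstructed section. QED

Call a comb *$n$-free* if it is unobstructed and its general deformation is a section $s$ with $H^1(s^*\mathcal T(-D))=0$ for every effective divisor $D$ of degree $n$. We use $n>0$ only when $C$ is smooth. By Lemma 3, applied with a large $D$, any comb can be made $n$-free. By semicontinuity, attaching a free curve preserves $n$-freeness.

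**Lemma 4.** *Let $\theta$ be a locally constant function from $n$-free combs to a $G$-set. Suppose that $\theta(f+E)=\theta(f)+\psi(E)$ for every free curve $E$. Then $\theta$ comes from a $G$-map on $\Pi(C)$.*

*Proof.* For any comb put $\theta(f)=\theta(f+\mathbf E)-\psi(\mathbf E)$, with $\mathbf E$ as in Lemma 3. Two choices of $\mathbf E$ are compared by attaching a third one to each. The function is locally constant, because free curves follow small deformations of $f$.

Let $E$ be any tree. Regard it as a comb over the component containing its point of attachment. By Lemma 3, some $E+\mathbf E$ deforms, with that point fixed, to a free curve $E'$. Then
$$\theta(f+E)+\psi(\mathbf E)=\theta(f+E')=\theta(f)+\psi(E)+\psi(\mathbf E).$$
QED

From now on, a *trait* is the spectrum of a complete discrete valuation ring $R\supset\kappa$ with algebraically closed residue field. Its fraction field is $K$, and the index 0 denotes closed fibres.

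**Lemma 5.** *For a family of fibrations $\mathcal Z\to\mathcal C$ over a trait, there is a $G$-map $\lambda:\Pi(C_0)\to\Pi(C_{\overline K})$ such that $\lambda[h_0]=[h_{\overline K}]$ for every family of combs $h$ over a finite extension of $R$.*

*Proof.* At a 0-free comb $f$ choose a chart $M$ which is smooth over $R$, connected, and has connected closed fibre. It has an $R$-point, so $M_{\overline K}$ is connected. Let $\lambda(f)$ be the class of its members. Every family with closed fibre $f$ lifts to $M$, so $\lambda$ is well defined and locally constant. Free curves lift along any family, so Lemma 4 applies. For arbitrary $h$, attach to $h_0$ the curves of Lemma 3 and lift them. QED

**Lemma 6.** *In Lemma 5 suppose $C_K$ smooth, and let $T$ be the normalization of $C_0$. There is a $G$-map $\Pi(T)\to\Pi(C_{\overline K})$ which sends $[h|_T]$ to $[h_{\overline K}]$ for every section $h$ over $\mathcal C$.*

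*Proof.* After a base change and a blow-up at the nodes, $C_0$ is the union of $T$ and of disjoint lines $P_1,\dots,P_r$, each meeting $T$ at its points 0 and 1. The fibration is constant on $P_i$, with fibre $V_i$. By Lemma 5, it is enough to find a $G$-map $\beta:\Pi(T)\to\Pi(C_0)$ with $\beta[h|_T]=[h]$ for the sections $h$ which are constant on each $P_i$.

Choose connecting families $W_i$ on $V_i$. Let $M$ be a component of the stack of $2r$-free combs over $T$. Let $M'$ be the dense open part where evaluation at the $2r$ points is defined and smooth. Then
$$M'\times_{\prod V_i^2}\prod W_i$$
is an irreducible family of combs over $C_0$. Define $\beta(M)$ to be its class minus $\sum\psi(W_i)$. Attaching a free curve at a general point is compatible with this construction, so Lemma 4 applies.

Given $h$, attach curves $\mathbf E$ along $T$ so that $h|_T+\mathbf E$ lies in some $M'$. Attach some $\varphi_i\in W_i$ at a third point $c_i$ of $P_i$. The resulting comb on $P_i$ is the limit of the members $z\mapsto\varphi_i(\epsilon/(z-c_i))$ of $W_i$. Since evaluation is smooth on $M'$, the comb on $T$ can follow this deformation. Hence $\beta[h|_T]=[h]$. QED

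## §4. Sections with prescribed local behaviour

Let $B$ be a smooth connected projective curve, and $S\subset B$ a finite set. We degenerate covers of $B$ as in Graber–Harris–Starr [GHS03] and de Jong–Starr [dJ/S03].

**Lemma 7.** *Let $T\to B$ be a finite cover of degree $m$, with $T$ smooth and connected. There is a pencil on $B\times\mathbf P^1$ with smooth generic member which contains:*

*(a) an integral curve $C_a$ with normalization $T$;*

*(b) a nodal curve $C_b$, the union of $m$ horizontal copies of $B$ and of vertical lines not above $S$.*

*If the cover is separable, $C_a$ can be taken nodal, with no node above $S$.*

*Proof.* Map $T$ to $\mathbf P^1$ by a general pencil in a line bundle $L$ of large degree. Then $T$ is birational to its image $C_a$, which has class $\mathrm{Nm}(L)\boxtimes\mathcal O(m)$. This class contains a curve $C_b$ whose nodes are off $C_a$, so the generic member of the pencil is smooth.

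Suppose the cover separable. Above the finitely many branch points and points of $S$, a general choice is an embedding. Above any other point, a tangency or a triple point imposes two conditions, so a general choice has none. QED

In the rest of this section $G=0$. Let $\mathcal X\to B$ be flat and projective, and smooth with SRC fibres outside $S$. A *model* is a fibration over $B$, or a family of fibrations over $B_R$, whose bad locus contains $S$ and which equals $\mathcal X$ outside its bad locus.

Over a trait, a rational section $h$ which is a morphism near the bad locus gives a family of combs, by semistable reduction. Hence
$$\lambda[h_0]=[h_{\overline K}].\tag{1}$$
For a constant family of fibrations, $\lambda$ is the identity.

Say that $\mathcal Z'$ *refines* $\mathcal Z$ if its bad locus is larger, and the identity extends to a morphism $\mathcal Z'\to\mathcal Z$ over a neighbourhood of the bad locus of $\mathcal Z$. By (1), taking handles then gives maps $\Pi(\mathcal Z')\to\Pi(\mathcal Z)$ which commute with $\lambda$.

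The next lemma is a form of Néron's dilatation. It holds over any ground field.

**Lemma 8.** *Let $R$ be a noetherian local domain over the ground field, and $A$ the local ring of $B_R$ at a closed point. Let $D=\{\delta=0\}\subset\mathrm{Spec}\,A$ be nonempty, finite and flat over $R$, and contain the points above $S$. Let $A'$ be a flat local $A$-algebra with $A/\delta^j=A'/\delta^j$ for all $j$. Let $x$ be an $A'[1/\delta]$-point of a standard smooth affine open set $X'$ of $\mathcal X_{A[1/\delta]}$.*

*For large $m$ there are smooth separated $A$-schemes $\mathcal Z_m$, equal to $\mathcal X$ off $D$, with the following properties.*

*(i) The fibres over $D$ are affine spaces, and $x\in\mathcal Z_m(A')$.*

*(ii) Let $\mathcal Z'$ be separated, of finite type over $A$, and equal to $\mathcal X$ off $D$. Let $D_1\subset D$ be the open set near which $x$ extends to a morphism to $\mathcal Z'$. For large $m$, the identity extends to a morphism $\mathcal Z_m\to\mathcal Z'$ over a neighbourhood of $D_1$.*

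*Proof.* Write $X'=\{h_1=\dots=h_r=0\}\subset\mathbf A^n$, with an invertible $r\times r$ minor in the Jacobian matrix $J$. Choose $\tilde x\in A[1/\delta]^n$ close to $x$ in the $\delta$-adic topology. There is $Q\in\mathrm{GL}_n(A[1/\delta])$ with $J(\tilde x)Q=(I_r\ 0)$, and the denominators of $Q^{\pm1}$ stay bounded as $\tilde x\to x$.

Substitute $y=\tilde x+\delta^mQy'$, with $m$ large and $\tilde x$ close enough for this $m$. The polynomials $\delta^{-m}h_i$ then have coefficients in $A$ and reduce to $y'_i$ modulo $\delta$. They define a smooth $A$-scheme, equal to $X'$ off $D$. Glue it to $\mathcal X$ along $X'$. This gives (i).

By quasi-compactness, (ii) is local on $D_1$. So suppose that $x$ lands in an affine open set $Z'$ of $\mathcal Z'$. Choose a function $e$ on $X'$ which vanishes off $Z'$ and satisfies $e(x)\equiv1\bmod\delta$. The coordinates of $Z'$ have the form $p_i/e^j$, with $p_i$ regular on $X'$ and $p_i(x)$ integral. For large $m$, the functions $e$ and $p_i$ are integral polynomials in $y'$, and $e\equiv1\bmod\delta$. This defines the morphism. QED

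When $R$ is the ground field and $A'$ is the completion of $A$, the integral points of $\mathcal Z_m$ form a small ball around $x$. Gluing these at the points of $S$ gives a *ball model*.

When a cover degenerates, the limit of a section may leave the prescribed balls. We correct this by transplanting the local degeneration onto a comb over $B$. A related idea was used by Roth and Starr [R/S09].

**Proposition 9.** *Let $\mathcal Y\to B$ be a model, and $T\to B$ a finite separable cover with $T$ smooth and connected. There is a map $\Pi(T)\to\Pi(B)$ which sends $[s|_T]$ to $[s]$ for every section $s$ of $\mathcal Y$.*

*In particular, if $\mathcal Y$ has a section over $T$, it has one over $B$. Sections which become equivalent over $T$ are equivalent.*

*Proof.* Take the pencil of Lemma 7, and let $\mathcal C$ be its completion at $b$, over $\mathcal O=\kappa[[\epsilon]]$. By Lemma 6 at $a$, it is enough to construct a map $\tau:\Pi(C_{\overline K})\to\Pi(B)$ with the same property. Fix a horizontal component $H\cong B$ of $C_b$. The map $\mathcal C\to B_{\mathcal O}$ is étale at the points of $H$ which are not nodes. These include $S$.

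*Step 1: a construction.* Let $R$ be a henselian noetherian local domain dominating $\mathcal O$, with algebraically closed residue field. Let $f:\mathcal C_R\dashrightarrow\mathcal X$ be a rational $B$-map which is defined at the generic point of $H$. It induces a rational section $s$ on $H$.

Let $v\in H$ be a point which is not a node. Let $A$ and $A'$ be the local rings of $B_R$ and $\mathcal C_R$ at $v$. Choose a standard smooth affine open set $X'$ containing the generic point of $s$. Then $f\in X'(A'[1/\delta'])$ for some nonunit $\delta'\notin\mathfrak m_RA'$. We may take $\delta'$ to vanish on any given relative divisor, in particular above $S$.

As $R$ is henselian, $A'/\delta'$ is finite and flat over $R$. By Nakayama's lemma it is a quotient of $A$. It therefore defines a relative Cartier divisor $\{\delta=0\}$ of $B_R$, with $\delta A'=\delta'A'$. Thus Lemma 8 applies. Doing this at finitely many points $v$, including those of $S$, gives models $\mathcal Z_m$ over $B_R$ to which $f$ is a morphism near these points.

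*Step 2: definition of $\tau$.* Now let $R$ be a trait, and $f$ a section of $\mathcal Y$ over the generic fibre of $\mathcal C_R$. Call a model $\mathcal Z$ over $B_R$ *adapted* to $f$ if:

- its bad points on $H$ are not nodes, and $f$ is a morphism to $\mathcal Z$ near them;
- its generic fibre refines $\mathcal Y$.

By Step 1 and Lemma 8(ii), adapted models exist, and any two are refined by a third. The limit $s$ of $f$ on $H$ is a section of $\mathcal Z_0$. Define $\tau(f)$ as the image of $[s]$ under
$$\Pi(\mathcal Z_0)\xrightarrow{\ \lambda\ }\Pi(\mathcal Z_{\overline K})\longrightarrow\Pi(\mathcal Y).$$
This does not depend on $\mathcal Z$, and is unchanged by extension of $R$. If $f$ comes from a section $s$ over $B$, then $\mathcal Y$ itself is adapted, so $\tau(f)=[s]$.

*Step 3: invariance.* Consider a family of combs over $C_{\overline K}$, parametrized by a smooth connected curve $\Gamma$. After a finite extension it is defined over $K$. Its handles form a rational map $f:C_K\times\Gamma\dashrightarrow\mathcal Y$, which is a morphism near the points above $S$. We must show that $\tau$ is constant on them.

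Choose a normal projective $\mathcal O$-model $\mathcal G$ of the completion of $\Gamma$ over which the closure of the graph of $f$, as a map to $\mathcal X$, is flat. The fibres of this graph are curves. By Zariski's main theorem, $f$ is therefore defined at the generic point of $H\times\{g\}$ for every $g\in\mathcal G_0$.

Let $R$ be the henselization of $\mathcal G$ at a closed point $g$. It is a normal domain. Consider the traits $\gamma$ which map to $\mathrm{Spec}\,R$, dominate $\mathcal O$, and have generic point above $\Gamma$. We claim that $\tau(f_\gamma)$ is the same for all of them. These traits include those centred at $g$, and extensions of the local ring of each component of $\mathcal G_0$ through $g$. Since $\mathcal G_0$ is connected, the claim finishes the proof.

Apply Step 1 over $R$ at the points of $S$. By Lemma 8(ii), we get a model $\mathcal Z$ which refines $\mathcal Y$ above $\Gamma$. Its pull-back by each $\gamma$ is adapted to $f_\gamma$. Attach curves to the limit section $s_g$ to make it unobstructed, and lift the result to a family $h$ of combs of $\mathcal Z$ over $R$.

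Let $\mathfrak p$ be the centre of $\gamma$. The handle of $h_{\mathfrak p}$ is equivalent in $\mathcal Z_{\mathfrak p}$ to the restriction of $f$ to $H\times\{\mathfrak p\}$. If $\mathfrak p$ is maximal, they are equal. Otherwise, both specialize to $s_g$ along the normalization of $R/\mathfrak p$, and (1) applies.

Hence $\tau(f_\gamma)$ is the class in $\Pi(\mathcal Y)$ of the handle of $h$ at the generic point of $\gamma$. That point lies above $\Gamma$. By (1) for $\mathcal Y$, this is also the class of the handle of $h$ at the generic point of $\mathrm{Spec}\,R$. This proves the claim. QED

## §5. Rational curves and algebraic equivalence

Kollár and Tian [Ko/T25] realize algebraic equivalence by deformations of curves of arbitrary genus. We need a version in genus 0.

**Proposition 10.** *Let $V$ be an SRC variety. The group of 1-cycles on $V$ modulo algebraic equivalence is generated by rational curves. Every weight $\psi$ on $V$ comes from a homomorphism from this group to $G$.*

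*Proof.* Consider the constant fibration over a smooth connected curve $C$. Any two maps $C\to V$ are joined by a very free curve over a finite separable extension of $\kappa(C)$. By (1) they become equivalent there. By Proposition 9, $G$ acts transitively on $\Pi(C)$. Comparing a map with a constant map gives the first assertion.

The action is also free. Apply Lemma 7 to a separable map $C\to\mathbf P^1$. By Lemma 6, it suffices to find a $G$-map $\Pi(C_{\overline K})\to G$ for the generic member of the pencil. All components of $C_b$ are rational, so the stable limit at $b$ of any comb has only rational components. Send the comb to the sum of their weights.

This sum is locally constant in families of stable maps with rational components, since normalizing the generic nodes gives families of trees. The limits of an irreducible family of combs form a connected set, by the properness of the space of stable maps and Zariski's connectedness theorem. So we obtain the required $G$-map.

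We may thus define $\psi(f)\in G$, for any $f:C\to V$, by
$$[f]=[\mathrm{constant}]+\psi(f).$$
For $C=\mathbf P^1$ this is the given weight, since $f$ degenerates to a constant map with $f$ attached. By Lemma 6, in a semistable family the value of $\psi$ on the smooth generic fibre is the sum of its values on the normalized components of the closed fibre.

Let $\rho:T\to C$ be any cover of degree $m$. Apply the last statement to semistable reductions of the pencil of Lemma 7 at $a$ and at $b$. As $C_a$ and $C_b$ are reduced, the new components are contracted. This gives $\psi(f\rho)=m\,\psi(f)$.

So $\psi$ is a homomorphism on 1-cycles. By semistable reduction it is invariant under specialization, hence under algebraic equivalence. QED

## §6. Rational points over constant field extensions

Let $k=\mathbf F(B)$, with $B$ geometrically connected, and let $\kappa=\overline{\mathbf F}$. Let $Y$ be an SRC variety over $k$, with a flat projective model $\mathcal X\to B$.

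We recall that $\overline Y$ is simply connected, and that $\mathrm{Pic}(Y_{k_s})=\mathrm{Pic}(\overline Y)$ is a lattice (see [Go14]). A class in $H^2(\,\cdot\,,\mu_N)$ has a degree in $\mathbf Z/N$ on each complete curve over an algebraically closed field. This degree is constant in families, because the Brauer group of a regular proper relative curve over a trait vanishes [Gr68, §3].

We use the following two theorems.

**Theorem 11** (Tian–Xu [T/X26, Theorems 1.6 and 1.7]). *For $\ell\ne p$, the map $H^2(\overline Y,\mu_{\ell^r})\to\mathrm{Hom}(\Lambda,\mathbf Z/\ell^r)$ is bijective.*

They state injectivity for $r=1$. The general case follows because $H^1(\overline Y,\mu_{\ell^j})=0$ for all $j$.

**Theorem 12** (Moret-Bailly [MB89, Théorème 1.3]). *Let $V$ be smooth and geometrically irreducible over a global field $k$. For finitely many places $v$, let $\Omega_v\subset V(k_v)$ be open and nonempty. Then $V$ has a point over a finite separable extension in which these places split completely, and all its localizations above $v$ lie in $\Omega_v$.*

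By Bloch–Srinivas [B/S83], some positive multiple $e\Delta$ of the diagonal of $\overline Y$ is equivalent to $e(\overline Y\times y)$ plus a cycle lying over a divisor of the first factor. Let this act on a 1-cycle $z$, moved off a suitable subset of codimension 2. We get divisors $D_j$ and 1-cycles $C_j$, independent of $z$, with
$$e\,z=\sum_j(D_j\cdot z)\,C_j\quad\text{in }\Lambda.\tag{2}$$
So $e\Lambda$ is finitely generated, and the intersection pairing is perfect after inverting $e$. One may take for $e$ the degree of a unirational parametrization. This justifies the examples of (P) in §1.

Call a prime $\ell$ *good* if $\ell\ne p$, or if $\ell=p$ and (P) holds. For good $\ell$, the group $\Lambda/\ell$ is finite. By (2), $\Lambda\otimes\mathbf Z_{(\ell)}$ is then finitely generated, so Galois acts on it through a finite quotient.

Call a finite subgroup $\mathcal B\subset\mathrm{Br}(Y)$ *sufficient at $\ell$* if every Galois-invariant homomorphism $\Lambda\to\mathbf Z/\ell^r$ is given by a class in $H^2(Y,\mu_{\ell^r})$ whose image lies in $\mathcal B+\mathrm{Br}(k)$.

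**Lemma 13.** *Let $\mathrm{Br}'(Y)$ be generated by the algebraic classes and the classes of order prime to $p$. It is finite modulo $\mathrm{Br}(k)$. Any finite subgroup which generates it modulo $\mathrm{Br}(k)$ is sufficient at all good primes.*

*Proof.* The group $H^1(k,\mathrm{Pic}\,\overline Y)$ is finite. So is the prime-to-$p$ part of $\mathrm{Br}(\overline Y)$, by Theorem 11 and (2).

For $\ell\ne p$, an invariant homomorphism is an invariant class in $H^2(\overline Y,\mu_{\ell^r})$. It descends to $Y$ by Hochschild–Serre, since $H^1(\overline Y,\mu_{\ell^r})=0$ and $\mathrm{cd}\,k=2$. For $\ell=p$, by (P), it is an invariant class in $\mathrm{Pic}(Y_{k_s})/p^r$. It descends since $\mathrm{cd}_p\,k\le1$, and the resulting Brauer class is algebraic. QED

Fix a connecting family $W$ on $\overline Y$. Let $\mathcal R$ be the scheme of free maps from $\mathbf P^1$ to the fibres of $\mathcal X_\kappa$ outside $S$, and let $\mathcal W$ be its component containing $W$. We always take $S$ nonempty, and so large that the very free members of $\mathcal W$ cover all these fibres.

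**Proposition 14.** *Let $\mathcal Y\to B$ be a model over $\mathbf F$ with bad set $S$. Let $s$ be a section over $\kappa$ which is equivalent to its Frobenius conjugate.*

*There is a quotient $G$ of $\Lambda$, on which Galois acts through $\mathrm{Gal}(\kappa/\mathbf F)$, and a $G$-torsor $\mathfrak O$ with a compatible continuous action, with the following properties.*

*(i) If $s$ is defined over $\mathbf F$, then $\mathfrak O$ has a fixed point.*

*(ii) Each $\xi\in H^2(\mathcal Y,\mu_N)$ defines a Frobenius-invariant function $\deg_\xi$ on $\mathfrak O$, with $\deg_\xi(o+z)=\deg_\xi(o)+\xi\cdot z$ for $z\in\Lambda$.*

*(iii) Fix $\xi$, and let $o\in\mathfrak O$ be fixed by $\mathrm{Fr}^{m_0}$. For every large multiple $m$ of $m_0$, there is a section over $\mathbf F_{q^m}$ of $\xi$-degree $\deg_\xi(o)$. It may be required to meet a given dense open set, and to avoid a given closed set of codimension 2.*

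*Proof.* Call a component of $\mathcal R$ *simple* if, on the components of its geometric generic fibre over $B$, evaluation at 0 has geometrically irreducible generic fibre over $\overline Y$. Thus $\mathcal W$ is simple.

We first show that any pointed tree, after members of $\mathcal W$ have been attached, deforms to a member of a simple component, with the marked point fixed. By Lemma 3 it deforms to a free curve $E$. Attach one more very free $\varphi\in\mathcal W$, and smooth $E+\varphi$.

To see that the resulting component is simple, move $E+\varphi$ into $\overline Y$, with $\varphi\in W$ and with the node at a general point $x$. Keep $E$ fixed, let $\varphi$ vary subject to $\varphi(0)=x$, and mark the point $\varphi(1)$. Evaluation on this family has geometrically irreducible generic fibre. Now apply (∗) to the smooth stack of pointed trees with free components.

Let $\mathfrak C$ be the set of components of the stack of 1-free combs. Let $M\in\mathfrak C$, and let $Q$ be simple. The combs $f+E$, with $f\in M$ and $E\in Q$, form an irreducible family. Indeed, this family is smooth over the universal curve of $M$. It is irreducible above the generic point of $B$, because $M$ sweeps out $\overline Y$ and $Q$ is simple. So it lies in one component $M+Q$.

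The free commutative monoid $\mathcal M$ on the simple components therefore acts on $\mathfrak C$. For any comb put
$$\{f\}=(f+\mathbf E)-|\mathbf E|\,\mathcal W\ \in\ \mathcal M^{-1}\mathfrak C,$$
where $\mathbf E\subset\mathcal W$ makes $f$ 1-free. As in Lemma 4, this is well defined and locally constant, and $\{f+E\}=\{f\}+Q$ for $E$ in a simple $Q$. In particular it commutes with Frobenius. By the first part of the proof, attaching any given pointed tree translates $\{f\}$ by an element of the group $\mathcal M^{\rm gp}$ which does not depend on $f$.

Equivalent sections thus lie in one orbit of $\mathcal M^{\rm gp}$. The orbit $\mathfrak O$ of $\{s\}$ is stable under Frobenius, and is a torsor under a quotient $G$ of $\mathcal M^{\rm gp}$. This gives (i).

For a tree $E$ put $\psi(E)=\{f+E\}-\{f\}\in G$, where $\{f\}\in\mathfrak O$. A suitable $f$ is obtained by joining $s$ to $E$ by a very free curve, which can follow small deformations of $E$. Hence $\psi$ is a weight. By Proposition 10, its restriction to $\overline Y$ gives a Galois-equivariant map $\Lambda\to G$. This map is onto, since every component of $\mathcal R$ meets the generic fibre. Degrees are additive and locally constant, which gives (ii).

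For (iii), write $o=M-\mu$ with $\mu\in\mathcal M$. Adding the same element of $\mathcal M$ to both, we may assume that $\mu$ is Frobenius-invariant and divisible by $N$, and that $M$ itself is fixed by $\mathrm{Fr}^{m_0}$. A dense open set $M'$ of sections in $M$ is then a geometrically irreducible variety over $\mathbf F_{q^{m_0}}$, on which the evaluation $M'\times B\to\mathcal Y$ is smooth. Its general member satisfies the two extra conditions. The Lang–Weil estimates conclude. QED

Distances between local points are measured in a projective embedding.

**Theorem 15.** *Let $\mathcal B$ be sufficient at all primes of a set $\mathcal L$, and let $(x_v)$ be an adelic point of $Y$ orthogonal to $\mathcal B$. Let $Z\subset\mathcal X$ be closed of codimension at least 2. Let $S$ be a finite set of places outside which $x_v$ reduces outside $Z$, and let $\varepsilon>0$.*

*There is $m_0$ prime to $\mathcal L$ such that, for every large multiple $m$ of $m_0$, some $y\in Y(k\mathbf F_{q^m})$ is within $\varepsilon$ of $x_v$ at all places above each $v\in S$, and reduces outside $Z$ at all other places. One may require $y$ to lie in a given dense open set.*

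*In particular, if $(x_v)$ is orthogonal to $\mathrm{Br}'(Y)$, one may take for $m_0$ a power of $p$, and $m_0=1$ under (P).*

*Proof.* By class field theory we may change $\mathcal B$ by constants so that it vanishes at every $x_v$. We are free to enlarge $S$ and to decrease $\varepsilon$. So assume that $\mathcal B$ extends to $\mathcal X$ outside $S$.

For $x$ in a dense open set $Y^\circ$, evaluation at 1 on $W_x=\{\varphi\in W:\varphi(0)=x\}$ has geometrically irreducible generic fibre. We take $Y^\circ$ defined over $k$, and move the $x_v$, $v\in S$, slightly into it.

*The model.* Let $\mathcal Y$ be a ball model around these points, of radius less than $\varepsilon$. Each $\alpha\in\mathcal B$ is split by an étale neighbourhood of $x_v$ in $Y_{k_v}$. By Hensel's lemma, $\alpha$ vanishes at all points of a small ball, over every complete extension of $k_v$. In particular it vanishes on the completion of $k(Y)$ along the fibre $\mathcal Y_v$. By purity [Č19], we have $\mathcal B\subset\mathrm{Br}(\mathcal Y)$ once the balls are small enough.

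*A section equivalent to its conjugate.* Call a local point $\varphi$ of $W$ *small* if it maps the closed unit disc into the ball of $\mathcal Y$. This is an open condition. Let $W$ be defined over a finite separable extension $k_1$ of $k$.

For each place $w$ of $k_1$ above $v\in S$, choose $\varphi_w\in W_{x_v}$ over a finite separable extension of $k_{1,w}$. Rescaling the parameter makes it small. By the implicit function theorem, every point close enough to $x_v$ is joined to $\varphi_w(1)$ by a small member of $W$. Choose a smaller ball model $\mathcal Y'$, over $\mathbf F$, whose balls consist of such points and lie in $Y^\circ$.

By Theorem 12, $\mathcal Y'$ has a section over a separable cover of $B$. By Proposition 9 it has a section $s$ over $B_\kappa$. Let $s'$ be its conjugate. The variety $W_s\times_YW_{s'}$, formed using evaluation at 1, is smooth and geometrically irreducible. After enlarging $k_1$, it contains a pair of small curves at every place above $S$.

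Theorem 12 gives a pair $(\varphi,\varphi')$ over a separable cover $T$ which is small at all points above $S$. The corresponding rational maps $T\times\mathbf A^1\dashrightarrow\mathcal Y$ are morphisms near these points. By (1), the sections $s=\varphi(0)$, $\varphi(1)=\varphi'(1)$ and $s'=\varphi'(0)$ are equivalent over $T$. By Proposition 9, $s$ and $s'$ are equivalent in $\mathcal Y$.

*The obstruction.* Apply Proposition 14. The class of $\mathfrak O$ lies in $H^1(\mathbf F,G)$, which is the torsion subgroup of $G/(\mathrm{Fr}-1)G$. It is represented by $g=\mathrm{Fr}(o)-o$. Suppose that some $\ell\in\mathcal L$ divides its order. Since $eG$ is finitely generated, there is a Frobenius-invariant homomorphism $G\to\mathbf Z/\ell^r$ which does not kill $g$.

On $\Lambda$, this homomorphism is given by some $\xi\in H^2(Y,\mu_{\ell^r})$ with image $\alpha+c$, where $\alpha\in\mathcal B$ and $c\in\mathrm{Br}(k)$. Evaluation at the $x_v$ shows that $\ell^rc=0$, so we may assume $c=0$. As $\alpha$ and all line bundles extend to $\mathcal Y$, so does $\xi$. Then
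$$\xi\cdot g=\deg_\xi\mathrm{Fr}(o)-\deg_\xi(o)=0,$$
a contradiction.

The order of the class is therefore prime to $\mathcal L$. The class dies over $\mathbf F_{q^{m_0}}$, for $m_0$ a suitable power of that order. Now use Proposition 14(iii). QED

## §7. Zero-cycles of degree 1

We pass from points to zero-cycles by a device of Liang [L13]. Fix $\mathcal B$ as in Lemma 13, a dense open set $Y_1\subset Y$, and a closed set $Z\subset\mathcal X$ of codimension at least 2. Take $S$ so large that, outside $S$, the group $\mathcal B$ extends to $\mathcal X$ and every closed fibre has a rational point off $Z$.

Let $\mathcal A_v$ be the free abelian group on the pairs $(L,x)$, with $L/k_v$ finite separable and $x\in Y_1(L)$. Call a homomorphism $\phi$ on $\mathcal A_v$ *continuous* if each $(L,x)$ has a radius within which
$$\phi(L',x')=[L':L]\,\phi(L,x)$$
for all finite separable $L'/L$. Evaluation of a Brauer class is continuous, by the argument with Hensel's lemma given above. A point of $Y_1$ over a finite separable extension of $k$ defines an element of each $\mathcal A_v$.

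**Proposition 16.** *Let $N$ be a product of good primes. There is a finite group $\mathcal B_S\subset\mathcal B+\mathrm{Br}(B\setminus S)$ with the following property.*

*For $v\in S$, let $\phi_v$ be continuous and killed by $N$, and let $z_v\in\mathcal A_v$. Suppose that $(z_v)_{v\in S}$ is orthogonal to $\mathcal B_S$. Then there are an integer $m$ prime to $N$ and a point $y$ of $Y_1$ over a finite separable extension of $k$ such that $\phi_v(y)=m\,\phi_v(z_v)$ for $v\in S$, and $y$ reduces outside $Z$ away from $S$.*

*Proof.* Let $N_0=N|\mathcal B|$, and let $y_0$ be a separable closed point of $Y_1$, of degree $d_0$. Put
$$\mathcal B_S=\mathcal B+\mathrm{Br}(B\setminus S)[N_0d_0].$$
Orthogonality to the constant classes shows that the degrees of the $z_v$ agree modulo $N_0d_0$. Add elements of $N_0d_0\mathcal A_v$ to make the $z_v$ effective. Then add multiples of $N_0y_0$ to give them a common degree $d>0$. Each $z_v$ is now a point with values in an étale $k_v$-algebra of degree $d$.

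Let $k_1/k$ be a finite Galois extension which trivializes the action on $\Lambda\otimes\mathbf Z_{(\ell)}$ for all $\ell\mid N$. By Krasner's lemma, some extension $k'/k$ of degree $d$ has the given completions at $S$, and is inert at an auxiliary place which splits in $k_1$. It is linearly disjoint from $k_1$, so $\mathcal B$ remains sufficient over $k'$ at the primes dividing $N$.

Complete the $z_v$ to an adelic point of $Y_{k'}$ by points which reduce outside $Z$. This adelic point is orthogonal to $\mathcal B$. Apply Theorem 15. QED

The next statement strengthens [T/X26, Theorem 1.4], which concerns the conjecture of [CT99]. It needs no smooth model, and it holds in Chow groups rather than in cohomology.

**Theorem 17.** *Let $(z_v)$ be a family of local zero-cycles on $Y$ orthogonal to $\mathrm{Br}(Y)$, and let $N$ be a product of good primes. Then some $z\in\mathrm{CH}_0(Y)$ agrees with $z_v$ in $\mathrm{CH}_0(Y_{k_v})/N$ for every $v$.*

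*Proof.* The $z_v$ have a common degree. By Bertini's theorem we may take them supported on separable points. The class map on $\mathcal A_v$ is continuous, by the implicit function theorem applied to a very free curve through the given point, defined over the given local field [Ko99]. Apply Proposition 16, and invert $m$ modulo $N$. For $S$ large, the degree is injective on $\mathrm{CH}_0(Y_{k_v})$ at the remaining places [Ko/Sz03]. QED

To change the ground field, we need to detect ramification by local points. The tame case is Harari's argument [H94]. The wild case follows Kato's analysis of the Swan conductor [Ka89].

**Lemma 18.** *Let $\mathcal V$ be a smooth $\mathbf F$-variety, $H$ a prime divisor with local ring $\mathcal O$, and $\alpha\in\mathrm{Br}(\mathcal V\setminus H)$. Suppose that $\alpha(\gamma)=0$ for every local field $L\supset\mathbf F$ and every $\gamma\in\mathcal V(\mathcal O_L)$ not contained in $H$. Then $\alpha\in\mathrm{Br}(\mathcal O)$.*

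*Proof.* Suppose not. We may shrink $\mathcal V$, take multiples of $\alpha$, and subtract elements of $\mathrm{Br}(\mathcal O)$. So assume that $\alpha$ is $\ell$-primary, and has prime order $\ell$ modulo $\mathrm{Br}(\mathcal O)$.

If $\ell\ne p$, its residue is a nontrivial character. By Chebotarev's theorem this character is nontrivial at some closed point of $H$. A transversal $\gamma$ through that point gives a contradiction.

Let $\ell=p$. As $\mathrm{Br}(\mathcal O)$ is $p$-divisible, we may assume $p\alpha=0$. Then $\alpha$ is represented by a rational 1-form $\omega$, taken modulo exact forms and the forms $(a^p-a)\,d\log b$. Its invariant at $\gamma$ is $\frac1p\mathrm{Tr}\,\mathrm{Res}\,\gamma^*\omega$.

Choose étale coordinates $y_0,y_1,\dots$, with $H=\{y_0=0\}$ and the other $y_i$ invertible. Choose $\omega$ whose coefficients in the basis $d\log y_i$ have the least possible pole order $n\ge0$. If $n=0$, the coefficient of $d\log y_0$ defines a nontrivial Artin–Schreier character on $H$, and we conclude as before.

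If $n>0$, then $d\omega$ also has pole order $n$. Otherwise the leading term of $\omega$ would be exact when $p\nmid n$. When $p\mid n$ it would, by Cartier's theorem, be exact up to $\sum(y_0^{-n/p}b_i)^p\,d\log y_i$. Either way $n$ could be lowered. So
$$d\omega=y_0^{-n}\sum_{i<j}c_{ij}\,d\log y_i\wedge d\log y_j,$$
with some $c_{ij}(P)\ne0$ at a closed point $P$ of $H$.

Over $\mathbf F(P)[[t]]$, start from $y_0=t^{p^2}$ and $y_h=y_h(P)$ for $h>0$. Multiply $y_j$ by $1+t$, and $y_i$ by $1+ut^{np^2-1}$, where $u\in\mathbf F(P)$. By Cartan's formula, the residue of $\omega$ on this arc is a constant plus $u\,c_{ij}(P)$. The terms of higher order in $u$ have no pole. The trace of the residue is therefore not constant in $u$, a contradiction. QED

We can now prove the main result.

**Theorem 19.** *Let $X$ be a smooth, projective, geometrically integral variety over a global function field $k_0$. Suppose that the field $k_0(X)$ is isomorphic to $k(Y)$, for some SRC variety $Y$ over some global function field $k$.*

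*(i) Let $\ell$ be a prime which is good for $Y$ and divides the index of $X$. Then there is $\alpha\in\mathrm{Br}(X)$ such that $\sum_v\mathrm{inv}_v\,\alpha(z_v)=1/\ell$ for every family of local zero-cycles of degree 1.*

*(ii) If some such family is orthogonal to $\mathrm{Br}(X)$, the index of $X$ is a power of $p$. If moreover $Y$ satisfies (P), then $X$ has a zero-cycle of degree 1.*

*Proof.* It suffices to prove (i). The fields $k_0=\mathbf F(B_0)$ and $k=\mathbf F(B)$ have the same constants. Choose a divisor $\mathfrak d$ of degree 1 on $B_0$. Take $\mathcal X$ normal, so that the rational map $\rho:\mathcal X\dashrightarrow B_0$ is defined outside a closed set $Z$ of codimension at least 2. Let $D$ be the divisor $\rho^*\mathfrak d$ on $Y$.

Let $\mathcal U$ be a dense open set common to $\mathcal X$ and to a model of $X$. We shrink it freely. In particular we take it smooth over $B$, and disjoint from $Z$ and from $\rho^*\mathfrak d$. For a local field $L\supset\mathbf F$ and $\gamma\in\mathcal U(L)$, the map $\rho\gamma$ extends to $\mathcal O_L$. Put
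$$\phi_0(\gamma)=\tfrac1\ell\deg_{\mathbf F}(\rho\gamma)^*\mathfrak d\in\mathbf Q/\mathbf Z.$$
If $y$ is a point of $\mathcal U$ over a global field, then on the corresponding complete curve
$$\deg_{\mathbf F}(\rho y)^*\mathfrak d\equiv0\pmod\ell.\tag{3}$$
Indeed, this degree is either 0, or the degree of an extension of $k_0$ over which $X$ has a point. We shall show that $\phi_0$ is given by a Brauer class.

*Step 1. For some power $N$ of $\ell$, the class $\chi\cup[D]\in H^3(Y,\mu_N)$ vanishes.*

Let $k_1/k$ be a finite Galois extension which contains $\mathbf F_{q^\ell}$ and trivializes the action on $\Lambda\otimes\mathbf Z_{(\ell)}$. By Hilbert's irreducibility theorem, $Y$ has a point over a finite separable extension $k'$ linearly disjoint from $k_1$. The constant field of $k'$ has degree prime to $\ell$ over $\mathbf F$.

Apply Proposition 14 over $k'$, to a ball model around this point, with $\xi$ the class of $\rho^*\mathfrak d$ modulo $\ell$. By part (iii), with $m$ prime to $\ell$, and by (3), the function $\deg_\xi$ vanishes at every fixed point of $\mathfrak O$. By part (i), there is a fixed point.

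Let $\Lambda'$ be the group of coinvariants of $\Lambda$ under $\mathrm{Gal}(k_s/k'\kappa)$. It follows that $z\mapsto(D\cdot z)/\ell$ vanishes on the kernel of $\mathrm{Fr}-1$ in $\Lambda'$. It therefore equals $\theta\circ(\mathrm{Fr}-1)$ for some $\theta:\Lambda'\to\mathbf Q_\ell/\mathbf Z_\ell$. By (2), $\theta$ is killed by some power $N\geq\ell$ of $\ell$.

Thus the cocycle $\sigma\mapsto\chi(\sigma)D$, with values in $\mathrm{Hom}(\Lambda,\frac1N\mathbf Z/\mathbf Z)$, is a coboundary over $k'$. It is then a coboundary over $k$, since everything factors through $\mathrm{Gal}(k_1/k)$. By Theorem 11 or by (P), the image of $\chi\cup[D]$ in $H^1(k,H^2(Y_{k_s},\mu_N))$ is zero. The two deeper terms of the Hochschild–Serre filtration vanish, as in Lemma 13. This proves Step 1.

*Step 2. There is $\alpha\in\mathrm{Br}(\mathcal U)$ with $\mathrm{inv}\,\alpha=\phi_0$.*

By Step 1 and the localization sequence, there is $\alpha_0\in\mathrm{Br}(Y\setminus|D|)[N]$ with the following property: on any open set of $Y$ where $D=\mathrm{div}(g)$, the class $\alpha_0-(\chi,g)$ is unramified. Spread out a finite cover by such open sets, and enlarge $S$. Then
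$$\phi=\phi_0-\mathrm{inv}\,\alpha_0$$
vanishes at every local point above $v\notin S$ which reduces outside $Z$. The function $\phi$ is continuous and killed by $N$. By (3) and the reciprocity law, its sum over all places vanishes on any global point.

Apply Proposition 16, with $Y_1$ the generic fibre of $\mathcal U\to B$. It shows that the character $\sum_{v\in S}\phi$ of $\bigoplus_{v\in S}\mathcal A_v$ vanishes on the annihilator of the finite group $\mathcal B_S$. So this character is given by some $\alpha_1\in\mathcal B_S$.

For $v\notin S$, the same argument applied to $S\cup\{v\}$ shows that $\phi$ is a multiple of the degree on $\mathcal A_v$. It vanishes at some $k_v$-point, so it is zero on $\mathcal A_v$. So is $\alpha_1$.

Put $\alpha=\alpha_0+\alpha_1$. Then $\mathrm{inv}\,\alpha(\gamma)=\phi_0(\gamma)$ whenever $\gamma\in\mathcal U(L)$ makes $L$ a finite separable extension of some $k_v$. Such points are dense in $\mathcal U(L)$, because $\mathcal U\to B$ is smooth. Both sides are locally constant, so they agree everywhere.

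*Step 3.* The function $\phi_0$ vanishes on the arcs centred at general points of the closure of any prime divisor of $X$, since such a divisor dominates $B_0$. By Lemma 18 and purity, $\alpha\in\mathrm{Br}(X)$.

Write $\mathfrak d=\sum n_vv$, where $v$ now runs over the places of $k_0$. By the definition of $\phi_0$ and by continuity, every local zero-cycle on $X$ satisfies
$$\mathrm{inv}_v\,\alpha(z_v)=n_v\deg(v)\deg(z_v)/\ell.$$
If all the $z_v$ have degree 1, the sum is $\deg(\mathfrak d)/\ell=1/\ell$. QED

**Remark.** Theorem 19 applies to the generic member $X$ of a pencil on an SRC variety $V$ over $\mathbf F$, provided $X$ is smooth and geometrically integral. Indeed, $X\times\mathbf P^1$ has the same function field as $V_{\mathbf F(u)}$.

**Remark.** Condition (P) is used only to identify the characters of $\Lambda$ of $p$-power order with flat cohomology classes. We do not know how to do this in general.

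## §8. Rational points on cubic hypersurfaces

**Theorem 20.** *Let $Y$ be a smooth cubic hypersurface of dimension at least 2 over a global function field $k$ of any characteristic. If some adelic point of $Y$ is orthogonal to $\mathrm{Br}(Y)$, then $Y(k)\neq\emptyset$. In dimension at least 3, the Hasse principle holds for $Y$.*

*Proof.* A very free curve on a smooth cubic surface section of $\overline Y$ is very free on $\overline Y$, so $Y$ is an SRC variety. In dimension at least 3, the Lefschetz theorems give $\mathrm{Br}'(Y)=\mathrm{Br}(k)$. So in both statements we have an adelic point orthogonal to $\mathrm{Br}'(Y)$.

If $p\ne2$, the classical unirational parametrization of degree 2 gives (P), and $m_0=1$ in Theorem 15. If $p=2$, then $m_0$ is a power of 2. In either case $Y$ has a point over $k\mathbf F_{q^{2^r}}$ for large $r$. The chord construction descends this point through each of the $r$ quadratic steps. QED

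**Remark.** For surfaces with $p\ne3$, Theorem 20 also follows from [T25] and the theorem of Alexeev and Schreieder [A/S26] that a cubic surface of index 1 has a rational point. In dimension at least 4, with $p>5$, it is due to Tian [T17]. The paper [A/S26] mentions an application of its theorem to the Hasse principle for cubic hypersurfaces, by Colliot-Thélène and Wittenberg, which we have not seen.
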